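\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem*{rem*}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

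\title[Integral points on complete intersections]{A uniform asymptotic formula for integral points on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hardy--Littlewood formula for the number of integral points of height at most $B$ on a complete intersection of $r$ hypersurfaces of degree $d$ in $\mathbb{A}^n$, non-singular at infinity, with an error term $O(B^{n-dr-\delta})$ that is independent of the coefficients. This holds for $n\geq(d2^d+1)r$, and $\delta$ tends to the best possible value $1$ as $n\to\infty$. As a consequence, the height of the smallest rational point on a smooth projective variety of this type is bounded in terms of Peyre's constant alone, with an asymptotically optimal exponent.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\mathbb{A}^n$ be cut out by a system $\ff=(f_1,\ldots,f_r)$ of polynomials with integer coefficients. For a box $\sB\subset\RR^n$, by which we mean a product of compact intervals, put
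\[
N(X,\sB)=\#\{\xx\in\sB\cap\ZZ^n;\ \ff(\xx)=0\},
\]
and write $N(X,B)$ when $\sB=[-B,B]^n$. If the $f_i$ have degree $d$ and $X$ is a complete intersection of large dimension, one expects $N(X,B)$ to grow like $B^{n-dr}$. We ask how much of this expectation can be proved uniformly in the coefficients of $\ff$.

One line of work gives upper bounds. Suppose that the leading forms define a non-singular variety of codimension $r$. For $r=1$ and $d\geq3$, Heath-Brown \cite{HB94} obtained the exponent $n-3+15/(n+5)$ by a $q$-analogue of van der Corput's method. Marmon \cite{Marmon} extended this to complete intersections, with the exponent $n-3r+O(r^2/n)$ and only a logarithmic dependence on the coefficients. In \cite{Marmon2} he proved the uniform estimate $N(X,B)\ll_{n,d,\epsilon}B^{n-3+\epsilon}$ for $r=1$, $d\geq4$ and $n\geq29$. Uniform bounds in all dimensions, with the exponent $n-r-1+\epsilon$ for forms, are the subject of the work of Heath-Brown \cite{HB02} and Salberger \cite{Salberger} on dimension growth.

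Another line of work gives asymptotic formulae for a fixed $X$. For $a\in(\QQ/\ZZ)^r$ of order $q$ and $\theta\in\RR^r$, let
\[
T(a)=q^{-n}\sum_{\xx\bmod q}e(a\cdot\ff(\xx)),\qquad
J(\theta)=\int_{\sB}e(\theta\cdot\ff(\xx))\,d\xx,
\]
where $e(t)=e^{2\pi it}$. The expected main term is
\[
V(X,\sB)=\mathfrak{S}\mathfrak{J},\qquad
\mathfrak{S}=\sum_{a\in(\QQ/\ZZ)^r}T(a),\qquad
\mathfrak{J}=\int_{\RR^r}J(\theta)\,d\theta.
\]
Birch \cite{Birch} proved the asymptotic formula for non-singular systems of forms with $n\geq(d-1)2^{d-1}r(r+1)+r$. Rydin Myerson \cite{Myerson,Myerson2} needs only $n>(d2^d+1)r$, provided that the system is generic when $d\geq4$. For improvements in the case of one form, see \cite{BP,DW}. The error terms in these results depend on $\ff$. Van Ittersum \cite{vI} made the dependence in Birch's theorem explicit. It is a large power of the size of the coefficients, so the formula says nothing unless the coefficients are bounded by a small power of $B$.

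We shall show that this dependence can be removed altogether.

\begin{thm}\label{thm:uniform}
Let
\[
X=\Spec\ZZ[X_1,\ldots,X_n]/(f_1,\ldots,f_r),
\]
where the leading forms $F_1,\ldots,F_r$ all have degree $d\geq2$, and suppose that
\[
Z=\Proj\QQ[X_1,\ldots,X_n]/(F_1,\ldots,F_r)
\]
is non-singular of codimension $r$. If $n\geq(d2^d+1)r$, there is a $\delta=\delta(n,d,r)$ in $(0,1)$ such that, for all $B\geq1$ and all boxes $\sB\subseteq[-B,B]^n$,
\[
N(X,\sB)=V(X,\sB)+O_{n,d}\bigl(B^{n-dr-\delta}\bigr).
\]
Here $\mathfrak{S}$ and $\mathfrak{J}$ converge absolutely and $0\leq V(X,\sB)\ll_{n,d}B^{n-dr}$. If $n>2^{d+8}d^2r^2$, one may take
\[
\delta=1-\frac{2^{d/2+4}\,dr}{\sqrt{n}}.
\]
\end{thm}

\begin{rem*}
No $\delta>1$ is admissible, even for a fixed cone $X$ with positive main term. Indeed, $N(X,B)$ is constant for $k\leq B<k+1$, while the main term increases by $\gg k^{n-dr-1}$.
\end{rem*}

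In particular $N(X,B)\ll_{n,d}B^{n-dr}$, which is the sharp form of the upper bounds above. Unlike the bounds of \cite{HB94,Marmon}, however, Theorem \ref{thm:uniform} requires the degrees to be equal and $n$ to be large in terms of $d$.

When the $f_i$ are forms, put $c_Z=V(X,[-1,1]^n)/(2\zeta(n-dr))$. This is Peyre's constant \cite{Peyre} for $Z$. We obtain a uniform version of Manin's conjecture, and a bound for the smallest point. The height is the naive height on $\mathbb{P}^{n-1}(\QQ)$.

\begin{cor*}
In the situation of Theorem \ref{thm:uniform}, suppose that $f_i=F_i$ for all $i$. Then $Z$ has
\[
c_ZB^{n-dr}+O_{n,d}\bigl(B^{n-dr-\delta}\bigr)
\]
rational points of height at most $B$. If $Z$ has points over every completion of $\QQ$, then it has a rational point of height $O_{n,d}(c_Z^{-1/\delta})$.
\end{cor*}

Thus the smallest point has height $O_{n,d}(c_Z^{-1-\epsilon})$ once $n$ is large in terms of $d$, $r$ and $\epsilon$. An inequality of this shape was suggested for diagonal cubic surfaces by Elsenhans and Jahnel \cite{EJ}, on the basis of computations. An example at the end of the paper shows that the exponent $1$ cannot be lowered in general.

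We deduce Theorem \ref{thm:uniform} from a result that allows singularities. Let $1\leq m\leq n$. We say that a system $\FF=(F_1,\ldots,F_r)$ of forms of degree $d$ over a field $k$ has \emph{rank at least $m$} if, for every non-zero $b\in\bar{k}^r$, the affine variety $\nabla(b\cdot\FF)=0$ has dimension at most $n-m$.

\begin{thm}\label{thm:main}
Let $X$ be defined by $f_1,\ldots,f_r\in\ZZ[X_1,\ldots,X_n]$ of degree $d\geq2$, whose leading forms have rank at least $m$ over $\QQ$. Let $0<\epsilon<1$ and $0<\delta\leq1-\epsilon$, and suppose that
\begin{equation}\label{eq:m}
m>2^d(dr+\delta),\qquad m\geq2^{d+7}d^2r^2\delta\epsilon^{-2}.
\end{equation}
Then $\mathfrak{S}$ and $\mathfrak{J}$ converge absolutely, and for $B\geq1$ and $\sB\subseteq[-B,B]^n$ we have
\[
N(X,\sB)=V(X,\sB)+O\bigl(B^{n-dr-\delta}\bigr),\qquad 0\leq V(X,\sB)\ll B^{n-dr},
\]
with implied constants depending only on $n,d,\delta,\epsilon$.
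\end{thm}

The proof is by the circle method. When the coefficients are large, the Weyl sum can be large near rationals whose denominators far exceed $B$, and neither the usual description of the major arcs nor the usual approximation on them is of use. We replace both.

In Section \ref{sec:large} we show that small integer combinations of points where the Weyl sum is large cannot have order $p$, for a prime $p$ of good reduction. This is a variant of Rydin Myerson's repulsion principle \cite{Myerson}, with the real place replaced by a prime that we are free to choose, as in \cite{HB94,Marmon}. In Section \ref{sec:major} we construct the major arcs from this property by Parseval's identity. We evaluate them only after averaging over numerators and real dilations, which leaves a counting problem in one variable whose error term is almost independent of the modulus. Section \ref{sec:proof} completes the proof. There a deformation argument deals with coefficients that exceed a large power of $B$.

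\subsubsection*{Notation}
We write $|\cdot|$ for the maximum norm of a vector, or of the coefficients of a polynomial or system, and $\|\cdot\|$ for the distance to the nearest integer vector in this norm. We put $\TT=\RR/\ZZ$.

\section{Preliminary Results from Algebraic Geometry}

The facts in this section are standard; compare \cite{Birch} and \cite{Marmon}.

\begin{lem}\label{lem:rank}
\begin{itemize}
\item[(i)] If $\FF$ defines a non-singular subscheme of codimension $r$ in $\mathbb{P}^{n-1}_{\QQ}$, then $\FF$ has rank at least $n-r+1$.
\item[(ii)] There are finitely many polynomials $\Delta_j$ over $\ZZ$ in the coefficients of $\FF$, depending only on $n,d,r,m$, such that over any field $\FF$ has rank at least $m$ if and only if some $\Delta_j(\FF)$ is non-zero.
\end{itemize}
\end{lem}

\begin{proof}
(i) After a change of basis over $\bar{\QQ}$ we may take $b=(1,0,\ldots,0)$. If the cone $\nabla F_1=0$ had dimension at least $r$, it would contain a non-trivial common zero of $F_2,\ldots,F_r$. By Euler's identity $F_1$ would vanish there too, contrary to the Jacobian criterion.

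(ii) Consider the pairs $(\FF,b)$, with $b\in\mathbb{P}^{r-1}_{\ZZ}$, for which the projective scheme $\nabla(b\cdot\FF)=0$ has dimension at least $n-m$. They form a closed set by \cite[Cor.~13.1.5]{EGA}. Its projection to the space of systems $\FF$ is closed as well, and we let the $\Delta_j$ define it.
\end{proof}

From now on $\FF$ has integer coefficients and rank at least $m$ over $\QQ$.

\begin{defn*}
A prime $p$ is \emph{good} if $p>d$ and $\FF$ has rank at least $m$ modulo $p$.
\end{defn*}

By Lemma \ref{lem:rank}(ii), all but $O_{n,d}(\log(2|\FF|))$ primes are good.

Put $\nu=n(d-1)$. For $\hh=(h_1,\ldots,h_{d-1})\in(\ZZ^n)^{d-1}=\ZZ^{\nu}$ let
\[
\Psi_i(\hh)=\nabla\partial_{h_1}\cdots\partial_{h_{d-1}}F_i\in\ZZ^n,
\]
where $\partial_h=h\cdot\nabla$. For $\alpha$ in $\RR^r$ or $\TT^r$ we write $\alpha\Psi=\sum_i\alpha_i\Psi_i$. As a function of any one of the $h_k$, each $\Psi_i$ is linear, with a symmetric matrix.

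\begin{lem}\label{lem:count}
Let $H\geq1$. Each of the following conditions is satisfied by $O_{n,d}(H^{\nu-m})$ points $\hh\in\ZZ^{\nu}$ with $|\hh|<2H$:
\begin{itemize}
\item[(i)] $b\Psi(\hh)\equiv0\pmod p$, where $p\geq H$ is good and $b\in\ZZ^r\setminus p\ZZ^r$;
\item[(ii)] $b\Psi(\hh)=0$, where $b\in\QQ^r\setminus\{0\}$.
\end{itemize}
\end{lem}

\begin{proof}
We have $b\Psi(\xx,\ldots,\xx)=(d-1)!\,\nabla(b\cdot\FF)(\xx)$. So over $\bar{\mathbb{F}}_p$ the cone $b\Psi=0$ meets the diagonal in dimension at most $n-m$. Each of its components contains the origin, and the diagonal has dimension $n$. Hence the cone has dimension at most $\nu-m$.

A variety over $\mathbb{F}_p$ of dimension $k$, defined by boundedly many equations of bounded degree, has $O(H^k)$ points in a box whose sides are $O(H)$ and less than $p$ (see \cite[\S3]{Marmon}). This gives (i). For (ii), clear denominators and apply (i) with a large good prime.
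\end{proof}

\section{\label{sec:large}Large Values of Exponential Sums}

Until the end of the proof of Theorem \ref{thm:main} its hypotheses are in force, and constants may depend on $n,d,\delta,\epsilon$. By (\ref{eq:m}) we can fix $K$ with
\begin{equation}\label{eq:K}
2^{d-1}<K\leq2^d,\qquad 2K(dr+\delta)<m.
\end{equation}
We put $\beta=2Kr(d-1)/m$, so that $1-\beta>1/d$.

Let $G=(\QQ/\ZZ)^r\times\RR^r$, with the product of counting measure and Lebesgue measure, and define $\pi:G\to\TT^r$ by $\pi(a,\theta)=a+\theta$. Put
\[
S(\alpha)=\sum_{\xx\in\sB\cap\ZZ^n}e(\alpha\cdot\ff(\xx)),\qquad I(a,\theta)=T(a)J(\theta).
\]
Our task is to compare $N(X,\sB)=\int_{\TT^r}S$ with $V(X,\sB)=\int_GI$.

For $\alpha\in\TT^r$ put $\ell_{\alpha}(\hh)=\|\alpha\Psi(\hh)\|$. For $\xi=(a,\theta)\in G$ put $\ell_{\xi}(\hh)=|\theta\Psi(\hh)|$ if $a\Psi(\hh)=0$, and $\ell_{\xi}(\hh)=\infty$ otherwise. For $\xi$ in either group, let
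\[
\cH(\xi,H)=\{\hh\in\ZZ^{\nu};\ |\hh|<H,\ \ell_{\xi}(\hh)<H^{d-1}B^{-d}\}.
\]
The first part of the next lemma is Birch's form of Weyl's inequality \cite[\S2]{Birch}, arranged so that no factor $\log B$ appears.

\begin{lem}\label{lem:weyl}
Let $0<\tau\leq1$.
\begin{itemize}
\item[(i)] Let $g$ be a real polynomial of degree at most $d$, whose part of degree $d$ is $\alpha\cdot\FF$. If $|\sum_{\xx\in\sB\cap\ZZ^n}e(g(\xx))|\geq\tau B^n$, then $\#\cH(\alpha,H)\gg\tau^KH^{\nu}$ for $1\leq H\leq B$.
\item[(ii)] If $\xi\in G$ and $|I(\xi)|\geq\tau B^n$, then $\#\cH(\xi,H)\gg\tau^KH^{\nu}$ for all $H\geq1$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Put $\kappa=\tau^{2^{d-1}}$. Weyl differencing $d-1$ times gives
\[
\kappa B^{\nu}\ll\sum_{|\hh|\leq2B}\ \prod_{j=1}^n\min\Bigl(1,\frac{1}{B\|(\alpha\Psi(\hh))_j\|}\Bigr).
\]
If $C$ is a large constant, we may discard the terms with $\ell_{\alpha}(\hh)>C/(\kappa B)$. Let $P=5B$, and cut $\TT^n$ into half-open cubes of side $1/\lceil P\rceil$. Fix $h_1,\ldots,h_{d-2}$. By taking differences, the number of $h_{d-1}$ in the sum for which $\alpha\Psi(\hh)$ lies in a given cube is at most the number of $h_{d-1}$ with $|h_{d-1}|<P$ and $\ell_{\alpha}(\hh)<1/P$. Summing over the cubes, we get
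\[
\#\{|\hh|<P;\ \ell_{\alpha}(\hh)<1/P\}\gg\kappa(\log(2/\kappa))^{-n}P^{\nu}\gg\tau^KP^{\nu}.
\]
Davenport's shrinking lemma \cite[Lemma 12.6]{Davenport} states that for a real symmetric $n\times n$ matrix $M$, $P\geq2$, $0<z\leq1/P$ and $0<t\leq1$,
\[
\#\{h\in\ZZ^n;\ |h|<tP,\ \|Mh\|<tz\}\gg_nt^n\,\#\{h\in\ZZ^n;\ |h|<P,\ \|Mh\|<z\}.
\]
We apply it to $h_1,\ldots,h_{d-1}$ in turn, with $t=H/P$, and (i) follows.

(ii) Let $\xi=(a,\theta)$. As $P\to\infty$,
\[
P^{-n}\sum_{\xx\in P\sB\cap\ZZ^n}e\bigl(a\cdot\ff(\xx)+\theta\cdot\ff(\xx/P)\bigr)\to I(\xi).
\]
So for large $P$, part (i), with $PB$ in place of both $B$ and $H$, gives $\gg\tau^K(PB)^{\nu}$ points $|\hh|<PB$ with $\|(a+P^{-d}\theta)\Psi(\hh)\|<1/(PB)$. Here $P^{-d}\theta\Psi(\hh)\to0$ uniformly in $\hh$, while $a\Psi(\hh)$ lies in a fixed finite group. For large $P$ these points therefore satisfy $a\Psi(\hh)=0$, and lie in $\cH(\xi,PB)$.

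With all but one of the $h_k$ fixed, we are now counting the points of a lattice in a bounded, open, symmetric convex set $\mathcal{C}$. For $0<t\leq1$ the set $t\mathcal{C}$ contains $\gg t^n$ times as many lattice points, because $\mathcal{C}$ is covered by $O(t^{-n})$ translates of $\frac{t}{2}\mathcal{C}$. We use this for each $h_k$ in turn, with $t=H/(PB)$.
\end{proof}

The following is an analogue of the positive correlation of multilinear varieties over finite fields, observed by Lovett \cite{Lovett}.

\begin{lem}\label{lem:intersect}
Let $H\geq1$, and suppose that $\#\cH(\xi_i,H)\geq\sigma H^{\nu}$ for $i=1,\ldots,s$. Then
\[
\#\bigcap_{i=1}^s\cH(\xi_i,2H)\geq5^{-\nu s}\sigma^sH^{\nu}.
\]
\end{lem}

\begin{proof}
Let $D_1,\ldots,D_s$ be sets of points $h\in\ZZ^n$ with $|h|<H$. The sum of $\#(D_1\cap(D_2+t_2)\cap\cdots\cap(D_s+t_s))$ over all $|t_i|<2H$ is $\prod_i\#D_i$. Taking the largest of these intersections and subtracting one of its elements, we find that
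\begin{equation}\label{eq:diff}
\#\bigcap_i(D_i-D_i)\geq(5H)^{-n(s-1)}\prod_i\#D_i.
\end{equation}
For $0\leq k\leq d-1$, let $N_k$ count the $s$-tuples $(\hh^{(1)},\ldots,\hh^{(s)})$ such that
\[
\ell_{\xi_i}(\hh^{(i)})<2^kH^{d-1}B^{-d}\quad\text{for all }i,
\]
where the first $k$ vectors of $\hh^{(i)}$ are independent of $i$ and have norm less than $2H$, and the remaining vectors have norm less than $H$. Then $N_0\geq(\sigma H^{\nu})^s$. Fix all vectors except those in position $k+1$, and let $D_i$ be the set of admissible values of $h^{(i)}_{k+1}$. Then (\ref{eq:diff}) and the triangle inequality give $N_{k+1}\geq(5H)^{-n(s-1)}N_k$. Finally, $N_{d-1}$ is the size of the intersection in the lemma.
\end{proof}

For $0<\tau\leq1$ let
\[
\cA(\tau)=\{\alpha\in\TT^r;\ |S(\alpha)|\geq\tau B^n\}.
\]
The next lemma is the repulsion property mentioned in the introduction.

\begin{lem}\label{lem:repel}
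For each $s$ there is a constant $C_s\geq1$ with the following property. Let $C_s\tau^{-sK/m}\leq H\leq B$, let $p\geq H$ be a good prime, and let $\lambda_1,\ldots,\lambda_s$ be integers with
\[
p\,(2H)^{d-1}\sum_i|\lambda_i|\leq B^d.
\]
Then, for $\alpha_1,\ldots,\alpha_s\in\cA(\tau)$, the point $\sum_i\lambda_i\alpha_i\in\TT^r$ does not have order $p$.
\end{lem}

\begin{proof}
Suppose that $\sum_i\lambda_i\alpha_i=b/p$ with $b\in\ZZ^r\setminus p\ZZ^r$. By Lemmas \ref{lem:weyl} and \ref{lem:intersect}, the sets $\cH(\alpha_i,2H)$ have $\gg_s\tau^{sK}H^{\nu}\geq C_s^mH^{\nu-m}$ common points. Each of them satisfies $\|b\Psi(\hh)/p\|<1/p$, so that $b\Psi(\hh)\equiv0\pmod p$. If $C_s$ is large, this contradicts Lemma \ref{lem:count}(i).
\end{proof}

\begin{defn*}
A set $\Omega\subseteq G$ is \emph{star-shaped} if $(a,\theta)\in\Omega$ implies $(ua,t\theta)\in\Omega$ for all $u\in\ZZ$ and $0\leq t\leq1$. We then put
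\[
\Omega^+=\{(a,2\theta);\ (a,\theta)\in\Omega\}.
\]
We let $\cA^*(\tau)$ be the smallest star-shaped set that contains all $\xi\in G$ with $|I(\xi)|\geq\tau B^n$.
\end{defn*}

To have a supply of good primes we shall sometimes assume, for a fixed $A$, that
\begin{equation}\label{eq:A}
|\ff|\leq B^A,\qquad B\text{ is sufficiently large}.
\end{equation}
Under this hypothesis all constants, including the lower bound for $B$, may also depend on $A$. There are then $O(\log B)$ primes that are not good. So for fixed $c>0$, every interval $[Y,2Y]$ with $Y\geq B^c$ contains a good prime.

\begin{prop}\label{prop:level}
\begin{itemize}
\item[(i)] For $0<\tau\leq1$ we have $\vol\cA^*(\tau)\ll\tau^{-\beta}B^{-dr}$. If $\tau\geq B^{-dr-\delta}$ and $B$ is large, then $\pi$ is injective on $\cA^*(\tau)^+$.
\item[(ii)] Assume (\ref{eq:A}). Then $\vol\cA(\tau)\ll\tau^{-\beta}B^{-dr}$ for $B^{-dr-\delta}\leq\tau\leq1$.
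\end{itemize}
\end{prop}

\begin{proof}
Let $C$ be a large constant, and put
\[
H=C\tau^{-2K/m},\qquad Y=\tfrac12B^d(2H)^{1-d},
\]
so that $Y^{-r}\ll\tau^{-\beta}B^{-dr}$. If $\tau\geq B^{-dr-\delta}$ and $B$ is large, then (\ref{eq:K}) gives $H\leq B$ and $Y\geq2B$.

(i) We claim that for $0<t\leq Y$ the map $(a,\theta)\mapsto a+t\theta$ is injective on $\cA^*(\tau)$. Let $\xi=(a,\theta)$ and $\xi'=(a',\theta')$ have the same image. Then $b=t(\theta-\theta')$ is a rational vector, equal to $a'-a$ modulo $\ZZ^r$. The conclusion of Lemma \ref{lem:weyl}(ii) holds on all of $\cA^*(\tau)$, since the operations in the definition of a star-shaped set can only enlarge $\cH(\xi,H)$. So by Lemma \ref{lem:intersect} there are $\gg C^mH^{\nu-m}$ points $\hh$ in $\cH(\xi,2H)\cap\cH(\xi',2H)$. For these, $b\Psi(\hh)$ is an integer vector of norm less than $1$, and hence zero. Lemma \ref{lem:count}(ii) forces $b=0$, and so $\xi=\xi'$.

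The map multiplies volumes by $t^r$. Taking $t=Y$ gives $\vol\cA^*(\tau)\leq Y^{-r}$, and taking $t=2$ gives the second assertion.

(ii) Choose a good prime $p\in[Y/2,Y]$. By Lemma \ref{lem:repel} with $(\lambda_1,\lambda_2)=(1,-1)$, the $p^r$ translates of $\cA(\tau)$ by the $p$-torsion points of $\TT^r$ are disjoint. Hence $\vol\cA(\tau)\leq p^{-r}$.
\end{proof}

Since $1-\beta>1/d$, dyadic summation in (i) gives
\begin{equation}\label{eq:tailI}
\int_G|I|\ll B^{n-dr},\qquad\int_{|I|<\tau B^n}|I|\ll\tau^{1/d}B^{n-dr}\quad(0<\tau\leq1),
\end{equation}
with no restriction on the coefficients. Under (\ref{eq:A}), part (ii) and the trivial estimate on the set $|S|<B^{n-dr-\delta}$ give
\begin{equation}\label{eq:tailS}
\int_{\TT^r\setminus\cA(\tau)}|S|\ll\bigl(\tau^{1/d}+B^{-\delta}\bigr)B^{n-dr}.
\end{equation}

\begin{rem}\label{rem:V}
By (\ref{eq:tailI}), $\mathfrak{S}$ and $\mathfrak{J}$ converge absolutely and $V(X,\sB)\ll B^{n-dr}$. By orthogonality, $\mathfrak{S}$ is the limit of $q^{r-n}\#\{\xx\bmod q;\ \ff(\xx)\equiv0\}$ along $q=k!$. By Fourier inversion, the image under $\ff$ of Lebesgue measure on $\sB$ has a continuous density, whose value at $0$ is $\mathfrak{J}$. Thus $V(X,\sB)$ is non-negative and increases with $\sB$. Replacing $\ff$ by $M\ff$, for a non-singular integer matrix $M$, multiplies $\mathfrak{S}$ by $|\det M|$ and divides $\mathfrak{J}$ by $|\det M|$. Hence $V(X,\sB)$, like $N(X,\sB)$, depends only on $\sB$ and the $\QQ$-span of the $f_i$.
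\end{rem}

\section{\label{sec:major}The Major Arcs}

In this section we assume (\ref{eq:A}), and we put
\[
\tau_0=B^{-d\delta},\qquad\gamma=\frac{\epsilon}{4r},\qquad\eta=2B^{2\gamma-d}.
\]
The second condition in (\ref{eq:m}) reads $m\geq2^{d+3}d^2\delta\gamma^{-2}$. It implies $\beta d\delta\leq\gamma$, so Proposition \ref{prop:level} gives
\begin{equation}\label{eq:vol}
\vol\cA(\tau_0/2)\ll B^{\gamma-dr},\qquad\vol\cA^*(\tau_0)\ll B^{\gamma-dr}.
\end{equation}

We first find rational approximations for most points of $\cA(\tau_0)$. The argument is in the spirit of Bogolyubov's lemma in additive number theory.

\begin{lem}\label{lem:character}
Let $E\subseteq\cA(\tau_0)$ be a Borel set with
\[
\vol E\geq2^{-r}B^{-dr-1-(r-1)\gamma},
\]
and let $U$ be a proper subspace of $\QQ^r$. Then there is a $v\in\ZZ^r\setminus U$ with $|v|\leq B^{O(1)}$ such that
\begin{equation}\label{eq:character}
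\vol\{\alpha\in E;\ \|v\cdot\alpha\|\leq\eta\}\geq\tfrac12B^{-\gamma}\vol E.
\end{equation}
\end{lem}

\begin{proof}
Put $s=\lceil1/\gamma\rceil$, $H=B^{\gamma/(2d)}$ and $L=\lfloor B^{d-\gamma}\rfloor$. Choose good primes $p\in[H,2H]$ and $p'\in[L/2,L]$. Since $2s+2\leq3/\gamma$ and $K\leq2^d$, we have
\[
\tau_0^{-(2s+2)K/m}\leq B^{3\gamma/(8d)}=o(H),\qquad H^dL=o(B^d).
\]
So Lemma \ref{lem:repel} gives the following two facts.
\begin{itemize}
\item[(a)] Multiplication by $p'$ is injective on $E$.
\item[(b)] No combination of $2s+2$ points of $E$ with integer coefficients in $[-L,L]$ has order $p$.
\end{itemize}

Choose $\alpha_0,\ldots,\alpha_s\in E$ and $\lambda_1,\ldots,\lambda_s\in\{1,\ldots,L\}$ independently and uniformly at random. For $v\in\ZZ^r$ put
\[
\rho_0(v)=\mathbb{E}\,e(p'v\cdot\alpha_0),\qquad\rho(v)=\mathbb{E}\,e(\lambda_1v\cdot\alpha_1).
\]
By (a), the random point $p'\alpha_0$ has a density bounded by $((p')^r\vol E)^{-1}\ll B^{1+2r\gamma}\leq B^{3/2}$. Hence, by Parseval's identity,
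\begin{equation}\label{eq:parseval}
\sum_{v\in\ZZ^r}|\rho_0(v)|^2<B^2.
\end{equation}
The random point $p'\alpha_0+\lambda_1\alpha_1+\cdots+\lambda_s\alpha_s$ has a bounded density $\Phi$. Let $b\in\ZZ^r$ be a primitive vector orthogonal to $U$. By (b), no two values of this random point differ by $b/p$. Therefore
\[
0=\int_{\TT^r}\Phi(\alpha)\Phi(\alpha+b/p)\,d\alpha=\sum_{v\in\ZZ^r}|\rho_0(v)|^2|\rho(v)|^{2s}e(v\cdot b/p).
\]
The terms with $v\in U$ are non-negative, and the term $v=0$ equals $1$. Consequently
\[
\sum_{v\notin U}|\rho_0(v)|^2|\rho(v)|^{2s}\geq1,
\]
and by (\ref{eq:parseval}) there is a $v\notin U$ with $|\rho(v)|\geq B^{-1/s}\geq B^{-\gamma}$. If $\|v\cdot\alpha\|>\eta$, the average of $e(\lambda v\cdot\alpha)$ over $1\leq\lambda\leq L$ has modulus at most $(2L\eta)^{-1}\leq\frac12B^{-\gamma}$. This proves (\ref{eq:character}).

It remains to bound $v$. Cut $\TT^r$ into cubes of side $1/P$, where $P=\lceil B^{A+2d+1}\rceil$. As $|\nabla S|\ll B^{n+A+d}$, every cube that meets $E$ lies in $\cA(\tau_0/2)$. If $|v|\geq P$, then the inequality $\|v\cdot\alpha\|\leq\eta$ holds on a proportion $O(\eta)$ of each cube. By (\ref{eq:vol}) and (\ref{eq:character}) we would get
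\[
B^{-dr-1-r\gamma}\ll\eta B^{\gamma-dr}\ll B^{3\gamma-d-dr}.
\]
This is false for large $B$, since $(r+3)\gamma\leq\epsilon<d-1$.
\end{proof}

\begin{prop}\label{prop:cover}
There is a set $\cM$ of $O(B^{r\gamma}\log B)$ non-singular integer $r\times r$ matrices, with entries of size at most $B^{O(1)}$, such that
\[
\vol\{\alpha\in\cA(\tau_0);\ \|M\alpha\|>\eta\text{ for all }M\in\cM\}<B^{-dr-1}.
\]
\end{prop}

\begin{proof}
We choose the matrices one at a time. Let $E$ be the part of $\cA(\tau_0)$ that is not yet covered, and suppose that $\vol E\geq B^{-dr-1}$. Apply Lemma \ref{lem:character} $r$ times. Each time take $U$ to be the span of the vectors already found, and then pass to the subset in (\ref{eq:character}). The vectors obtained are the rows of a non-singular matrix $M$, and $\|M\alpha\|\leq\eta$ holds on a proportion at least $2^{-r}B^{-r\gamma}$ of $E$. The process therefore stops after $O(B^{r\gamma}\log B)$ steps.
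\end{proof}

The denominators of these approximations may be large powers of $B$. The next lemma is insensitive to this. The description of the solutions of a congruence used in its proof is well known.

\begin{lem}\label{lem:lines}
Let $g\in\ZZ[X_1,\ldots,X_n]$ and $g'\in\RR[X_1,\ldots,X_n]$ have degree at most $d$. Let $k\geq1$ have $\omega(k)$ distinct prime factors, and let $\psi$ be a Schwartz function on $\RR$. Then
\begin{multline*}
\sum_{\substack{\xx\in\sB\cap\ZZ^n\\k\mid g(\xx)}}\psi(g'(\xx))
=\frac{\#\{\xx\bmod k;\ k\mid g(\xx)\}}{k^n}\int_{\sB}\psi(g'(\xx))\,d\xx\\
+O_{n,d,\psi}\bigl(d^{\omega(k)}B^{n-1}\bigr).
\end{multline*}
\end{lem}

\begin{proof}
First let $n=1$. We claim that the solutions of $g(x)\equiv0\pmod{p^j}$ form a union of at most $d$ residue classes modulo powers of $p$. This is clear if $g$ is constant. Otherwise, assign to each solution a nearest root of $g$ in $\bar{\QQ}_p$. Among the solutions assigned to a root $z$, choose $x_0$ with $|x_0-z|_p$ maximal. Then $x_0\neq z$, since otherwise $z+p^i$, for large $i$, would be a more distant solution assigned to $z$. The integers $x$ with $|x-x_0|_p\leq|x_0-z|_p$ form a residue class that contains all solutions assigned to $z$. They satisfy $|x-z'|_p\leq|x_0-z'|_p$ for every root $z'$, so they are all solutions. This proves the claim.

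Such classes are nested or disjoint. So by the Chinese remainder theorem, the solutions of $k\mid g(x)$ form at most $d^{\omega(k)}$ disjoint arithmetic progressions. The function $1_{\sB}\cdot(\psi\circ g')$ has total variation $O_{d,\psi}(1)$, because $g'$ has at most $d$ intervals of monotonicity. Its sum over a progression of any difference $k'$ is therefore $1/k'$ times its integral, up to an error $O_{d,\psi}(1)$. This settles the case $n=1$.

In general, we treat the coordinates one at a time. In each, we replace the sum over $x_j$ by an average over a residue modulo $k$, used in $g$, and an integral over an independent real variable, used in $g'$. For fixed values of the other variables the error is $O(d^{\omega(k)})$, and the other variables have total mass $O(B^{n-1})$.
\end{proof}

Fix a smooth function $\chi\geq0$, supported in $[1,2]$, with integral $1$. To a star-shaped Borel set $\Omega$ we attach the weight
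\[
w(a,\theta)=\int\chi(t)1_{\Omega}(a,\theta/t)\,dt,
\]
which satisfies $1_{\Omega}\leq w\leq1_{\Omega^+}$.

\begin{prop}\label{prop:major}
Suppose that $\vol\Omega<\infty$, and that $a$ has order at most $B^{O(1)}$ for all $(a,\theta)\in\Omega$. Then
\[
\int_Gw\cdot(S\circ\pi-I)\ll B^{n-1+\epsilon/8}\vol\Omega.
\]
\end{prop}

\begin{proof}
Let $q$ denote the order of $a$. The set of $\theta$ with $(a,\theta)\in\Omega$ is unchanged when $a$ is multiplied by a unit modulo $q$. So the left hand side is the integral over $(a,\theta)\in\Omega$ of
\begin{equation}\label{eq:average}
\frac{1}{\varphi(q)}\sum_{u\in(\ZZ/q\ZZ)^{\times}}\int\chi(t)t^r\bigl(S(ua+t\theta)-I(ua,t\theta)\bigr)\,dt.
\end{equation}
Write $a=b/q$ with $b\in\ZZ^r$, and put $g=b\cdot\ff$, $g'=\theta\cdot\ff$ and $\psi(y)=\int\chi(t)t^re(ty)\,dt$. We have
\[
\sum_{u\in(\ZZ/q\ZZ)^{\times}}e(ug(\xx)/q)=\sum_{k\mid q,\ k\mid g(\xx)}k\,\mu(q/k).
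\]
Thus (\ref{eq:average}) equals $\varphi(q)^{-1}\sum_{k\mid q}k\,\mu(q/k)R_k$, where $R_k$ is the error term in Lemma \ref{lem:lines}. This is
\[
\ll\frac{q}{\varphi(q)}(2d)^{\omega(q)}B^{n-1}\ll B^{n-1+\epsilon/8}.\qedhere
\]
\end{proof}

\section{\label{sec:proof}Proof of the Main Result}

We now prove Theorem \ref{thm:main}. By Remark \ref{rem:V} only the asymptotic formula remains, and we may assume that $B$ is large.

For a polynomial $g$ put $g^{\circ}=g-g(0)$. Let $\Lambda$ be the lattice of integer polynomials in the $\QQ$-span of $f_1^{\circ},\ldots,f_r^{\circ}$, and let $\hgt(\ff)$ be its covolume for the Euclidean norm on coefficients. We call $\ff$ \emph{primitive} if the $f_i^{\circ}$ form a basis of $\Lambda$.

We shall use two classical estimates for polynomials $g$ of degree at most $d$, which follow from \cite[Theorems 2.6 and 1.6]{ACK}:
\begin{equation}\label{eq:ACK}
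\sum_{\xx\bmod q}e(g(\xx)/q)\ll q^{n-1/(2d)},\qquad
\int_{[-1,1]^n}e(g(\xx))\,d\xx\ll|g^{\circ}|^{-1/(2d)}.
\end{equation}
In the first, $g$ has integer coefficients and no prime factor of $q$ divides $g^{\circ}$. In the second, $g$ is real. In particular, for primitive $\ff$ and $a$ of order $q$,
\begin{equation}\label{eq:T}
T(a)\ll q^{-1/(2d)}.
\end{equation}

\begin{lem}\label{lem:moderate}
For every fixed $A_1$, Theorem \ref{thm:main} holds for systems with $\hgt(\ff)\leq B^{A_1}$, with an implied constant that may depend on $A_1$.
\end{lem}

\begin{proof}
A reduced basis $\bg$ of $\Lambda$ satisfies $|\bg|\ll\hgt(\ff)$, and the span of $\ff$ has a basis $\bg-c$ with $c\in\QQ^r$. We use Remark \ref{rem:V}. If $c$ has denominator $k>1$, then $k(\bg-c)$ has no zero modulo $k$, so $N(X,\sB)=V(X,\sB)=0$. Both also vanish if $|c|>\max_{\xx\in\sB}|\bg(\xx)|$. In the remaining case we replace $\ff$ by $\bg-c$. We may thus assume that $\ff$ is primitive and that (\ref{eq:A}) holds with $A=A_1+d+1$.

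Let $\cM$ be as in Proposition \ref{prop:cover}, and put
\[
\Omega_M=\{(a,\theta)\in G;\ Ma=0,\ |M\theta|\leq\eta\},\qquad
\Omega=\cA^*(\tau_0)\cup\bigcup_{M\in\cM}\Omega_M.
\]
The equation $Ma=0$ has $|\det M|$ solutions, so $\vol\Omega_M=(2\eta)^r$. We have $\pi(\Omega_M)=\{\alpha;\ \|M\alpha\|\leq\eta\}$, and $\pi$ is injective on $\Omega_M^+$ because $4\eta<1$. The set $\Omega$ is star-shaped. By (\ref{eq:T}) and the bound for the entries of $M$, every $a$ occurring in $\Omega$ has order at most $B^{O(1)}$. By (\ref{eq:vol}),
\begin{equation}\label{eq:Omega}
\vol\Omega\ll B^{\gamma-dr}+\eta^rB^{r\gamma}\log B\ll B^{3\epsilon/4-dr}\log B.
\end{equation}

The map $\pi$ need not be injective on $\Omega^+$, and we must estimate the overlap. Let
\[
\cO_M=\{\xi\in\Omega^+\setminus\Omega_M^+;\ \|M\pi(\xi)\|\leq2\eta\},\qquad\cO=\bigcup_{M\in\cM}\cO_M.
\]
Suppose that two distinct points of $\Omega^+$ have the same image. By Proposition \ref{prop:level}(i), one of them lies in some $\Omega_M^+$, and then the other lies in $\cO_M$. So $\pi$ is injective on $\Omega^+\setminus\cO$.

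To bound $\vol\cO_M$, fix $(a,\theta)\in\Omega^+$. Choose a unit $u$ modulo the order of $a$ and a number $t\in[1,2]$ independently and uniformly at random. If $(ua,t\theta)\in\cO_M$, then for some row $v$ of $M$ we have $\|uv\cdot a+tv\cdot\theta\|\leq2\eta$, although the conditions $v\cdot a=0$ and $|tv\cdot\theta|\leq2\eta$ do not both hold. Let $k$ be the order of $v\cdot a$, and let $y=v\cdot\theta$. Then there is an integer $j\neq0$ with
\[
|ty-j/k|\leq2\eta,\qquad uv\cdot a=-j/k\ \text{ in }\QQ/\ZZ.
\]
For given $v$ and $j$, these are independent events of probability at most $\min(1,4\eta/|y|)$ and $1/\varphi(k)$. At most $4k(|y|+\eta)$ values $j\neq0$ can occur, so each row contributes at most $20\eta k/\varphi(k)$. The probability that $(ua,t\theta)\in\cO_M$ is therefore $O(\eta\log B)$. Since $\Omega^+$ is star-shaped, the integral of this probability over $(a,\theta)\in\Omega^+$ equals $\vol\cO_M\int_1^2t^{-r}dt$. Summing over $M$, and using $(r+2)\gamma<1\leq d-1$, we obtain
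\begin{equation}\label{eq:overlap}
\vol\cO\ll\eta B^{r\gamma}(\log B)^2\vol\Omega\ll B^{-1}\vol\Omega.
\end{equation}

Let $w$ be the weight attached to $\Omega$. As $\pi$ is injective on $\Omega^+\setminus\cO$,
\[
\int_{G\setminus\cO}w\cdot(S\circ\pi)=\int_{\TT^r}WS,
\]
where $0\leq W\leq1$, and $W=1$ on $\pi(\Omega)\setminus\pi(\cO)$. By Proposition \ref{prop:cover} and (\ref{eq:tailS}), the integral of $|S|$ over the complement of $\pi(\Omega)$ is $O(B^{n-dr-\delta})$. Hence
\[
N(X,\sB)=\int_Gw\cdot(S\circ\pi)+O\bigl(B^{n-dr-\delta}+B^n\vol\cO\bigr).
\]
On the other hand $w=1$ on $\cA^*(\tau_0)$, so (\ref{eq:tailI}) gives
\[
V(X,\sB)=\int_GwI+O\bigl(B^{n-dr-\delta}\bigr).
\]
By Proposition \ref{prop:major}, (\ref{eq:Omega}) and (\ref{eq:overlap}), we conclude that
\[
N(X,\sB)-V(X,\sB)\ll B^{n-dr-\delta}+B^{n-dr-1+7\epsilon/8}\log B\ll B^{n-dr-\delta}.\qedhere
\]
\end{proof}

For the remaining systems we show that both $V(X,\sB)$ and $N(X,\sB)$ are small.

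\begin{lem}\label{lem:large}
There is a constant $A_0$ such that $V(X,\sB)\ll B^{n-dr-1}$ whenever $\hgt(\ff)\geq B^{A_0}$.
\end{lem}

\begin{proof}
By Remark \ref{rem:V} we may take $\sB=[-B,B]^n$. As in the previous proof, either $V(X,\sB)=0$ or we may take $\ff$ to be primitive. Suppose that $|I(a,\theta)|\geq B^{n-d}$. By (\ref{eq:T}) and (\ref{eq:ACK}), both the order of $a$ and $|\theta\cdot\ff^{\circ}|$ are $O(B^{2d^2})$. There are $O(B^{2d^2(r+1)})$ such $a$, and the set of such $\theta$ has volume $O(B^{2d^2r}/\hgt(\ff))$. With (\ref{eq:tailI}) this gives
\[
V(X,\sB)\ll B^{n+2d^2(2r+1)}\hgt(\ff)^{-1}+B^{n-dr-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A_1\geq A_0$ be a large constant. By Lemmas \ref{lem:moderate} and \ref{lem:large}, it suffices to show that $N(X,\sB)\ll B^{n-dr-\delta}$ when $\hgt(\ff)>B^{A_1}$. We may assume that $N(X,\sB)>0$.

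As in \cite[Theorem 4]{HB02}, consider the space $U$ of rational polynomials of degree at most $d$ that vanish at all the points counted by $N(X,\sB)$. By Cramer's rule it has a basis $u_1,\ldots,u_l$ of integer polynomials with $|u_i|\ll B^C$, where $C=C(n,d)$. The map $u\mapsto u^{\circ}$ is injective on $U$, since $U$ contains no non-zero constant. If $l=r$, then $\hgt(\ff)\ll B^{Cr}$, which we exclude by taking $A_1>Cr$. So $l>r$.

Let $\Delta$ be one of the polynomials of Lemma \ref{lem:rank}(ii) with $\Delta(\FF)\neq0$. Applied to the parts of degree $d$, it defines a non-zero polynomial function of bounded degree on $U^r$. It is therefore non-zero at some $\bg=(g_1,\ldots,g_r)$, where the $g_i$ are combinations of $u_1,\ldots,u_l$ with bounded integer coefficients. The $g_i$ are linearly independent, by the rank condition. Choose $u\in\{u_1,\ldots,u_l\}$ outside their span, and for $t\in\ZZ$ put
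\[
\bg_t=(g_1+tu,g_2,\ldots,g_r)\in U^r.
\]
For all but $O(1)$ values of $t$ we have $\Delta(\bg_t)\neq0$, and then $\bg_t$ satisfies the hypotheses of Theorem \ref{thm:main}.

The exterior product of the components of $\bg_t^{\circ}$ is $z_0+tz_1$, where $z_0$ and $z_1$ are linearly independent integer vectors of size $O(B^{Cr})$. The height $\hgt(\bg_t)$ is the Euclidean length of $z_0+tz_1$ divided by the greatest common divisor of its coordinates. This divisor divides $(z_0+tz_1)\wedge z_1=z_0\wedge z_1\neq0$, so it is $O(B^{2Cr})$. We can therefore choose $t\asymp B^{A_0+2Cr+1}$ with
\[
\Delta(\bg_t)\neq0,\qquad B^{A_0}\leq\hgt(\bg_t)\leq B^{O(1)}.
\]
Let $X'$ be defined by $\bg_t$. Both Lemma \ref{lem:moderate} and Lemma \ref{lem:large} apply to $X'$, and so
\[
N(X,\sB)\leq N(X',\sB)=V(X',\sB)+O\bigl(B^{n-dr-\delta}\bigr)\ll B^{n-dr-\delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
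By Lemma \ref{lem:rank}(i) we may take $m=n-r+1>d2^dr$. Then (\ref{eq:m}) holds with $\epsilon=1/2$ and a small $\delta=\delta(n,d,r)>0$. If $n>2^{d+8}d^2r^2$, take instead $\epsilon=2^{d/2+4}dr/\sqrt{n}$ and $\delta=1-\epsilon$. Then
\[
m\geq n/2=2^{d+7}d^2r^2\epsilon^{-2}>2^d(dr+1),
\]
so (\ref{eq:m}) holds again.
\end{proof}

\begin{proof}[Proof of the Corollary]
By homogeneity, $V(X,[-B,B]^n)=2\zeta(n-dr)c_ZB^{n-dr}$, and $c_Z\ll_{n,d}1$ by Theorem \ref{thm:uniform}. The number of rational points of height at most $B$ is
\[
\frac12\sum_{k\leq B}\mu(k)\bigl(N(X,B/k)-1\bigr).
\]
Since $n-dr-\delta>1$, the first assertion follows from Theorem \ref{thm:uniform}. Suppose that $Z$ has points over every completion of $\QQ$. These points are non-singular, so $\mathfrak{J}$ and all the factors in the absolutely convergent Euler product for $\mathfrak{S}$ are positive. Thus $c_Z>0$, and the main term exceeds the error term when $B$ is a sufficiently large constant multiple of $c_Z^{-1/\delta}$.
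\end{proof}

\begin{rem*}
The exponent $1/\delta$ in the Corollary cannot in general be replaced by a number less than $1$. Let $d$ be even and $n>d2^d$, and put
\[
F=2^d(X_1-X_2)^d-X_2^d+X_3^d+\cdots+X_n^d.
\]
This form is non-singular and vanishes at $(1,1,1,0,\ldots,0)$, so its singular series and integral are positive. For a large prime $p$, let $Z$ be the hypersurface $F(pX_1,X_2,\ldots,X_n)=0$. A non-zero integer solution has $x_2\neq0$ and $2|px_1-x_2|\leq|x_2|$. Hence $x_1\neq0$ and $|x_2|\geq2p/3$.

The singular integral of $Z$ is at least $1/p$ times that of $F$, and the local densities at primes other than $p$ are those of $F$. The density at $p$ is $\gg1$ by the Lang--Weil estimate and Hensel's lemma, since the equation reduces to a non-singular diagonal equation in $n-1$ variables. So $c_Z\gg1/p$, while every rational point of $Z$ has height at least $2p/3$.
\end{rem*}

\end{document}
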